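\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Del}{Del}
\DeclareMathOperator{\cell}{cell}
\DeclareMathOperator{\own}{own}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}

\title{Packing and covering in the plane in time $2^{O(\sqrt n)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a maximum-weight set of pairwise disjoint objects among $n$ rectangles, segments, polygons or polygonal curves in the plane can be found in time $2^{O(\sqrt n)}$, up to a factor polynomial in the input size. We obtain the same bound for \textsc{Weighted Dominating Set} in disk graphs, for weighted covering with disks, and for facility location and \textsc{$k$-Median} in edge-weighted planar graphs. The previous bound for these problems was $2^{O(\sqrt n\log n)}$, and the new one is optimal under the Exponential Time Hypothesis (ETH).

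All results follow from one deterministic polynomial-space algorithm. It selects $k$ out of $n$ objects in time $(2n/k)^{O(\sqrt k)}$, improving the $n^{O(\sqrt k)}$ bound of [Marx and Pilipczuk, ESA 2015; TALG 2022]. The main ingredient is a theorem of Ruzsa--Szemer\'edi type: the Delaunay graphs of all subsets of $n$ sites together contain only $\delta^{-O(1)}$ edge-disjoint matchings of size $\delta n$, where each matching comes from a single subset.
\end{abstract}

\section{Introduction}

Separators are the main source of subexponential algorithms in the plane. The theorem of Lipton and Tarjan~\cite{LT} leads to $2^{O(\sqrt n)}$ time algorithms for \textsc{Independent Set} and \textsc{Dominating Set} in planar graphs, and the ETH rules out anything faster~\cite{Book}. For geometric problems, the first algorithms usually lost a factor $\log n$ in the exponent. De Berg et al.\ removed this factor for \textsc{Euclidean TSP}~\cite{TSP} and for many problems on intersection graphs of fat objects~\cite{Framework}. Both results use packing arguments to find a separator of the \emph{input} that a solution can cross in only few ways.

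These packing arguments fail for thin objects such as rectangles or segments. Here the best known approach is to separate the \emph{solution}. Marx and Pilipczuk~\cite{MP} observed that the Voronoi diagram of an optimal set of $k$ objects has a balanced separator through $O(\sqrt k)$ cells. Guessing the objects of these cells solves a broad family of packing and covering problems in time $n^{O(\sqrt k)}$. When $k$ is large, this bound is $2^{O(\sqrt n\log n)}$, whereas the ETH only excludes $2^{o(\sqrt n)}$. The gap appears, for instance, in the first row of the table of bounds for segment and string graphs by Bonnet and Rz\k{a}\.zewski~\cite{BR}.

In this paper we close the gap. The logarithm is the price of naming an object of the separator, and we show that a constant number of bits per object is enough on average. The difficulty is that two objects can be Voronoi neighbors in one solution and far apart in another. We prove that there is nevertheless one sparse graph that contains, for every solution, all neighboring pairs except those meeting a small set of objects.

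\subsection{Voronoi systems}

We work with an abstraction of the setting of~\cite{MP}. One may read $p<_zq$ as ``$p$ is closer to $z$ than $q$ is'' and think of $T_p$ as a shortest-path tree.

\begin{definition}\label{def:system}
A \emph{Voronoi system} consists of a simple planar graph $G$, a set $S$ of $n$ \emph{sites}, and a linear order $<_z$ on $S$ for every vertex $z$. Each site $p$ has a spanning tree $T_p$ of $G$, a \emph{root} $r_p\in V(G)$, and a \emph{body} $B_p\subseteq V(G)$ containing $r_p$. Distinct sites $p,q$ are \emph{compatible} if $p<_zq$ for all $z\in B_p$ and $q<_zp$ for all $z\in B_q$. We require:
\begin{enumerate}
\item[(V)] If $p,q$ are compatible and $p<_zq$, then $p<_{z'}q$ for every $z'$ on the path from $z$ to $r_p$ in $T_p$.
\end{enumerate}
\end{definition}

A set $D\subseteq S$ is \emph{admissible} if its sites are pairwise compatible. For such a nonempty $D$, the \emph{owner} $\own_D(z)$ of a vertex $z$ is the $<_z$-smallest site of $D$. The \emph{cell} $\cell_D(p)$ is the set of vertices owned by $p$. The \emph{Delaunay graph} $\Del(D)$ has vertex set $D$, and two sites are adjacent if an edge of $G$ joins their cells. Given \emph{profits} $g_z\colon S\to\mathbb Q$, the \emph{value} of $D$ is
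\[
\val(D)=\sum_{z\in V(G)}g_z(\own_D(z)),\qquad\text{with }\val(\emptyset)=0 .
\]

\subsection{Results}

We write $|I|$ for the total size of the input.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given a Voronoi system with $n$ sites, profits, and an integer $1\le k\le n$, computes for every $i\le k$ an admissible set of size $i$ and maximum value, if one exists. It uses polynomial space and time
\[
(2n/k)^{O(\sqrt k)}\cdot|I|^{O(1)}\;\le\;2^{O(\sqrt n)}\cdot|I|^{O(1)} .
\]
\end{theorem}

The algorithm rests on the following combinatorial statement.

\begin{theorem}\label{thm:rs}
Let $D_1,\dots,D_t$ be admissible sets in a Voronoi system with $n$ sites. Suppose that $M_i$ is a matching with at least $\delta n>0$ edges in $\Del(D_i)$, and that no pair of sites belongs to two of these matchings. Then $t=O(\delta^{-216})$.
\end{theorem}

The bound does not depend on $n$ or on $G$. This contrasts with the problem of Ruzsa and Szemer\'edi~\cite{RS} for general graphs, which can have $n^{\Omega(1/\log\log n)}$ edge-disjoint induced matchings of linear size~\cite{FLN}. We have not tried to optimize any constant.

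\subsection{Applications and relationship to other work}

\paragraph{Packing.}
Our first application is \textsc{Maximum Weight Independent Set} in string graphs that are given with a representation.

\begin{corollary}\label{cor:pack}
Suppose we are given $n$ weighted objects that are either connected vertex sets of a planar graph, or segments, polygonal curves and simple polygons in the plane. A maximum-weight set of $k$ pairwise disjoint objects can be found in time $(2n/k)^{O(\sqrt k)}|I|^{O(1)}$. Without the constraint on $k$, the time is $2^{O(\sqrt n)}|I|^{O(1)}$.
\end{corollary}

The bound $2^{O(\sqrt n)}$ was known for fat objects~\cite{Framework} and for map graphs~\cite{Clique}. To our knowledge, it is new already for unweighted axis-parallel rectangles and for segments. Like~\cite{MP}, we need the representation. Without one, the method of Fox and Pach~\cite{FP}, combined with optimal separators for string graphs~\cite{DRSW}, takes time $2^{O(n^{2/3}\log n)}$; see~\cite{BR}.

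\paragraph{Covering and facility location.}
Consider $n$ facilities and a set of clients, all located in a metric space. A facility $p$ has a radius $\rho_p$ and an opening cost $w_p\ge0$, and a client $z$ has a penalty function $f_z$. We seek a nonempty set $D$ of at most $k$ facilities that minimizes
\begin{equation}\label{eq:fl}
\sum_{p\in D}w_p+\sum_{z}f_z\Bigl(\min_{p\in D}\bigl(\dist(p,z)-\rho_p\bigr)\Bigr).
\end{equation}
Only $n$ values of each $f_z$ matter, and we regard them as part of the input.

\begin{corollary}\label{cor:fl}
In the Euclidean plane, and in connected planar graphs with positive edge lengths, \eqref{eq:fl} can be minimized in time $(2n/k)^{O(\sqrt k)}|I|^{O(1)}\le2^{O(\sqrt n)}|I|^{O(1)}$.
\end{corollary}

All numbers are rational. Profits are only added, subtracted and compared, so irrational penalties such as Euclidean distances can be handled on a real RAM. Table~\ref{tab} lists special cases.

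\begin{table}[ht]
\centering
\begin{tabular}{l|c|c}
Problem & Via~\cite{MP} & This paper\\\hline
Weighted independent set of rectangles, segments, curves & $2^{O(\sqrt n\log n)}$ & $2^{O(\sqrt n)}$\\
Weighted dominating set in disk graphs & $2^{O(\sqrt n\log n)}$ & $2^{O(\sqrt n)}$\\
Weighted set cover and hitting set for disks & $2^{O(\sqrt n\log n)}$ & $2^{O(\sqrt n)}$\\
Weighted distance-$d$ domination in planar graphs & $2^{O(\sqrt n\log n)}$ & $2^{O(\sqrt n)}$\\
Facility location and $k$-median in planar graphs & $2^{O(\sqrt n\log n)}$ & $2^{O(\sqrt n)}$
\end{tabular}
\caption{Run times up to polynomial factors, where $n$ is the number of objects to choose from. Planar graphs may have edge lengths, and $d$ and $k$ are part of the input.}
\label{tab}
\end{table}

For \textsc{Dominating Set}, the $2^{O(\sqrt n)}$ algorithm of~\cite{Framework} needs unit weights and objects of similar size. De Berg and Kisfaludi-Bak~\cite{dBK} proved that in $\mathbb R^3$, dropping either assumption rules out time $2^{o(n)}$ under the ETH. Corollary~\ref{cor:fl} shows that for disks in the plane both can be dropped at no cost.

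For Euclidean clustering, $n^{O(\sqrt k)}$ algorithms go back to Hwang, Chang and Lee~\cite{HCL}; see also~\cite{Bane}. Two recent preprints~\cite{Blessing,KMeans} apply separators to exact Euclidean clustering, and we claim no priority for that special case.

\subsection{Tightness of the results}

Under the ETH, no problem in Table~\ref{tab} can be solved in time $2^{o(\sqrt n)}$. This is known for \textsc{Independent Set} in planar graphs~\cite{Book} and in segment graphs~\cite{BR}. For rectangles, take a visibility representation of a planar graph~\cite{TT}, thicken its bars, and replace each edge by two thin overlapping rectangles. This gives $O(n)$ rectangles whose intersection graph is the planar graph with every edge subdivided twice. The independence number grows by exactly the number of edges.

The other rows contain \textsc{Dominating Set} in induced subgraphs of the grid, for which the lower bound is proved in~\cite{Framework}. For \textsc{$k$-Median}, note that $k$ vertices have cost $n-k$ exactly if they are dominating. The exponent $\sqrt k$ is also optimal under the ETH~\cite{MP}. Finally, the covering results do not extend to arbitrary objects, since \textsc{Dominating Set} in segment graphs has no $2^{o(n)}$ algorithm under the ETH~\cite{BR}.

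\subsection{Techniques}

The outer recursion is that of Marx and Pilipczuk~\cite{MP}, which builds on ideas from approximation schemes~\cite{AHW}. We guess a separator of the solution, discard the sites that would take over a vertex of it, and solve the remaining parts independently. Our contribution is a much shorter list of separators.

To prove Theorem~\ref{thm:rs}, we look at three solutions at once. Consider a site $p$ that is matched in all three. Suppose that each of its three matching edges is destroyed by many sites that belong to the other two solutions. A sparse sample of these destroyers is compatible with $p$ and provides three Delaunay neighbors of $p$. By planarity, this can happen for only few sites $p$. Hence many edges survive in the intersection of two other solutions, up to a few obstacles that we remove by sampling in the style of Clarkson and Shor~\cite{CS}. Three rounds of this argument give the theorem (Section~\ref{sec:rs}).

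Adding large matchings greedily then yields sparse graphs, which we call skeletons, that miss no large matching of any Delaunay graph. The same passage from Ruzsa--Szemer\'edi graphs to sparse covers is used for streaming algorithms by Goel, Kapralov and Khanna~\cite{GKK}. Skeletons allow us to name most sites of a solution cheaply once a neighbor is known. In Section~\ref{sec:toolkit} we find a separator that has few components and a small total naming cost. That proof adapts the levels and fundamental cycles of~\cite{LT,Miller}, and its bound has the Euclidean-norm form of~\cite{GM,Djidjev}.

Finding a large matching outside a given graph is itself a packing problem. In Section~\ref{sec:algo} we approximate it using the skeletons of smaller order, so the skeletons can be computed one after another.

\section{Preliminaries}

Logarithms are binary. We fix a Voronoi system. Adding edges to $G$ preserves (V) and all values, and only enlarges Delaunay graphs. So we assume that $G$ is a plane triangulation with at least four vertices, and we fix an ordering of its edges.

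\paragraph{Plane graphs.}
In a connected plane multigraph, the cycles are the minimal edge cuts of the dual. The edges outside a spanning tree form a spanning tree of the dual. We add edge sets modulo $2$. An edge set is \emph{even} if all its degrees are even; it is then the boundary of a set of faces. It \emph{separates} two vertices not on it if the faces at exactly one of them belong to this set. In that case every path between the two contains a vertex of the even set.

A simple bipartite planar graph on $v$ vertices has at most $2v$ edges, which gives the following.

\begin{observation}\label{obs:three}
Let $X,Y$ be disjoint vertex sets of a simple planar graph. If every vertex of $X$ has at least three neighbors in $Y$, then $|X|\le2|Y|$.
\end{observation}

\paragraph{Cells.}
Let $D$ be admissible and nonempty. By (V), each $\cell_D(p)$ induces a subtree of $T_p$, and it contains $B_p$. These subtrees form the \emph{cell forest} of $D$. If $p\in Q\subseteq D$, then $\cell_D(p)\subseteq\cell_Q(p)$.

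Contracting the cell forest gives a connected plane multigraph $H_D$ on $D$. Its underlying simple graph is $\Del(D)$, which is therefore planar. The edges of $H_D$ are the edges of $G$ outside the forest, and its faces are the faces of $G$. The \emph{corners} of a face are the owners of its three vertices. A face is \emph{trichromatic} if its corners are distinct. For an edge $a$ of $G$, let $\pi_D(a)$ be the sum of $a$ and the two paths in the cell forest from its ends to their roots.

\paragraph{Portals.}
The \emph{portals} of an admissible set $Q$ are the edges on its trichromatic faces and, for each edge of $\Del(Q)$, the first edge of $G$ that joins the two cells.

Let $a$ be an edge of $H_D$ with distinct ends $u,v$. It has \emph{support} $\{u,v,w\}$ if it lies on a trichromatic face with these corners. It has support $\{u,v\}$ if no trichromatic face has both $u$ and $v$ as corners and $a$ is the first edge joining their cells. Every edge of $\Del(D)$ is thus represented by some edge that has a support.

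\begin{lemma}\label{lem:portal}
An admissible set $Q$ has at most $9|Q|$ portals. If an edge $a$ of $H_D$ has support $X$ and $X\subseteq Q\subseteq D$, then $a$ is a portal of $Q$.
\end{lemma}
\begin{proof}
Apply Observation~\ref{obs:three} to the incidence graph of trichromatic faces and sites. It shows that $Q$ has at most $2|Q|$ such faces. Moreover, $\Del(Q)$ has at most $3|Q|$ edges.

A trichromatic face of $D$ with corners in $Q$ is trichromatic for $Q$, so only the case $X=\{u,v\}$ remains. Let $K_X\supseteq K_Q\supseteq K_D$ be the sets of edges joining the cells of $u$ and $v$ with respect to $X$, $Q$ and $D$. The set $K_X$ is a minimal cut of $G$, hence a cycle of the dual. Every face that contains an edge of $K_D$ contains exactly two, since it is not trichromatic. Thus $K_D$ is the whole cycle, and $K_D=K_Q$.
\end{proof}

Our separators will also use a constant number of arbitrary edges. The next lemma lets us guess them from a set whose size does not depend on $G$. Its proof is in Appendix~\ref{app}.

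\begin{lemma}[$\star$]\label{lem:W}
In polynomial time one can compute a set $W$ of $O(n^6)$ edges of $G$ with the following property. Let $D$ be admissible, and let $a$ be an edge of $H_D$ with ends $u,v$, possibly equal. Then there is a set $A\subseteq W$ of at most two edges, all of whose ends are owned by $u$ or $v$, such that $\pi_D(a)+\sum_{b\in A}\pi_D(b)$ is even and separates no two roots of sites in $D\setminus\{u,v\}$.
\end{lemma}

\paragraph{Links.}
A \emph{link} is a tuple $(p,q,x,y)$, where $p,q$ are compatible sites, $xy\in E(G)$, $p<_xq$ and $q<_yp$. A site $s$ \emph{blocks} the link if $s<_xp$ or $s<_yq$. Neither $p$ nor $q$ blocks it. Two sites of an admissible set $D$ are adjacent in $\Del(D)$ exactly if they have a link with no blocker in $D$.

For a set $M$ of links, let $V(M)$ be the set of their sites. We call $M$ a \emph{clean matching} if no two of its links share a site, $V(M)$ is admissible, and no site of $V(M)$ blocks a link of $M$. Every matching of a Delaunay graph is represented by a clean matching. Conversely, a clean matching $M$ is a matching of $\Del(V(M))$.

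\section{Matchings in Delaunay graphs}\label{sec:rs}

We first isolate the sampling argument. Let $\mathcal C_1,\dots,\mathcal C_t$ be disjoint sets of \emph{claims}. Each claim has a \emph{holder} in $S$ and a set of \emph{obstacles} in $S$. Let $D_1,\dots,D_t\subseteq S$ be sets such that the claims of $\mathcal C_i$ have distinct holders, all in $D_i$, and no obstacles in $D_i$.

We call these data \emph{sparse} if $|X|\le2|Y_1\cup Y_2\cup Y_3|$ whenever indices $i_1,i_2,i_3$ and sets $X,Y_1,Y_2,Y_3\subseteq S$ satisfy the following for all $\{a,b,c\}=\{1,2,3\}$:
\begin{enumerate}
\item[(i)] $Y_a\subseteq(D_{i_b}\cap D_{i_c})\setminus D_{i_a}$;
\item[(ii)] every $p\in X$ holds a claim of $\mathcal C_{i_a}$, and this claim has an obstacle in $Y_a$.
\end{enumerate}
In this situation the sets $X,Y_1,Y_2,Y_3$ are pairwise disjoint. Also, $D_{i_a}$ contains all of them except $Y_a$.

\begin{lemma}\label{lem:thin}
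Suppose the data are sparse and there are at least $\delta tn$ claims. Then some $D_i$ has a subset $F$ such that at least $\delta^6tn/300$ claims have their holder in $F$ and no obstacle in $F$.
\end{lemma}
\begin{proof}
We have $\delta\le1$, so $s=\lceil16/\delta^3\rceil\le17/\delta^3$. Consider the tuples $(p,i_1,i_2,i_3)$ such that $p$ holds a claim $e_a\in\mathcal C_{i_a}$ for $a=1,2,3$. The indices need not be distinct. By convexity, there are at least $\delta^3t^3n$ such tuples. A tuple is \emph{bad} if, for all $\{a,b,c\}=\{1,2,3\}$, the claim $e_a$ has at least $s$ obstacles in $D_{i_b}\cap D_{i_c}$.

Fix $i_1,i_2,i_3$, and let $m$ be the number of sites $p$ that give a bad tuple. Sample each site independently with probability $2/s$. Let $Y_a$ be the set of sampled sites in $(D_{i_b}\cap D_{i_c})\setminus D_{i_a}$, and let $X$ be the set of sites satisfying (ii) for all three values of $a$. Each of the $m$ sites lies in $X$ with probability at least $1-3\mathrm e^{-2}>1/2$. Taking expectations in the definition of sparsity gives $m/2\le4n/s$. Hence $m\le\delta^3n/2$.

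So at least $\delta^3t^3n/2$ tuples are not bad. By symmetry, in at least $\delta^3t^3n/6$ tuples the claim $e_1$ has fewer than $s$ obstacles in $D_{i_2}\cap D_{i_3}$. By averaging, we can fix $i_2,i_3$ so that at least $\delta^3tn/6$ claims have their holder, and fewer than $s$ obstacles, in $D_{i_2}\cap D_{i_3}$.

Put each site of $D_{i_2}\cap D_{i_3}$ into $F$ independently with probability $1/s$. Each of these claims has its holder and no obstacle in $F$ with probability at least $s^{-1}(1-1/s)^{s-1}\ge1/(\mathrm es)$. The lemma follows because $6\cdot17\cdot\mathrm e<300$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rs}]
Represent each edge of $M_i$ by a link $(p,q,x,y)$ with no blocker in $D_i$. We apply Lemma~\ref{lem:thin} three times.

\paragraph{First round.}
The claims of $\mathcal C_i$ are the links of $M_i$. The holder of $(p,q,x,y)$ is $p$, and its obstacles are its blockers.

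To check sparsity, let $X,Y_1,Y_2,Y_3$ satisfy (i) and (ii), and let $D$ be their union. Any two sites of $D$ lie in a common $D_{i_a}$, so $D$ is admissible. By Observation~\ref{obs:three}, it suffices to show that every $p\in X$ has a neighbor in each $Y_a$ in $\Del(D)$. Let $(p,q,x,y)$ be the claim of $p$ in $\mathcal C_{i_a}$. All its blockers in $D$ lie in $Y_a$, and there is at least one.
\begin{itemize}
\item Suppose $\own_D(x)\ne p$. Let $z$ be the first vertex outside $\cell_D(p)$ on the path from $r_p$ to $x$ in $T_p$. This path lies in $\cell_{D_{i_a}}(p)$. So $\own_D(z)$ is not in $D_{i_a}$, and thus it is in $Y_a$. It is adjacent to $p$ through the edge of the path that enters $z$.
\item Suppose $\own_D(x)=p$. Then a blocker $s\in D$ satisfies $s<_yq$. Hence $\own_D(y)<_yq$, so $\own_D(y)$ is a blocker and lies in $Y_a$. It is adjacent to $p$ through $xy$.
\end{itemize}
We obtain an admissible set $F_1$ and at least $\delta_1tn$ links with $p\in F_1$ and no blocker in $F_1$, where $\delta_1=\delta^6/300$.

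\paragraph{Second round.}
We repeat the argument on these links, now with $q$ as the holder. This gives an admissible set $F_2$ and a set $\mathcal L$ of at least $\delta_2tn$ links, where $\delta_2=\delta_1^6/300$. Every link of $\mathcal L$ has $p\in F_1$, $q\in F_2$ and no blocker in $F_1\cup F_2$. The set $F_1\cup F_2$ need not be admissible, which is why one more round is needed.

\paragraph{Third round.}
For each site $p$ that is the first site of a link in $\mathcal L$, its \emph{red tree} is the union of the paths in $T_p$ from $r_p$ to $x$, over all links $(p,q,x,y)\in\mathcal L$. Define the \emph{blue tree} of a second site $q$ in the same way, using $T_q$ and $y$. No link of $\mathcal L$ has a blocker in $F_1\cup F_2$, so (V) gives:
\begin{equation}\label{eq:trees}
\text{if $D\subseteq F_1\cup F_2$ is admissible and $s\in D$, then the trees of $s$ lie in $\cell_D(s)$.}
\end{equation}
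Taking $D=F_1$ and $D=F_2$ shows that trees of the same color are pairwise disjoint.

Let $\Gamma$ be the bipartite graph in which a red and a blue tree are adjacent if they intersect or are joined by an edge of $G$. The links of $\mathcal L$ give distinct edges of $\Gamma$. By \eqref{eq:trees} with $D=V(M_i\cap\mathcal L)$, the ends of the edges given by $M_i\cap\mathcal L$ are pairwise disjoint trees. So they induce a planar subgraph of $\Gamma$. Contract the matching edges in this subgraph and color the result with six colors. The largest color class gives an induced matching $I_i$ of $\Gamma$ with at least $|M_i\cap\mathcal L|/6$ edges.

We identify red trees with their sites and apply Lemma~\ref{lem:thin} to new data. The claims of $\mathcal C_i$ are the edges of $I_i$, and the role of $D_i$ is played by the set of their red ends. The holder of an edge is its red end. Its obstacles are the other neighbors of its blue end in $\Gamma$.

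To check sparsity, let $X,Y_1,Y_2,Y_3$ satisfy (i) and (ii), and put $Y=Y_1\cup Y_2\cup Y_3$. For $p\in X$ and $a\in\{1,2,3\}$, let $\beta$ be the blue partner of $p$ in $I_{i_a}$. The neighbors of $\beta$ in $X\cup Y$ are $p$ and a nonempty subset of $Y_a$. In particular, $\beta$ determines $(p,a)$. Moreover, $G$ has a path from the red tree of $p$ to a red tree of $Y_a$ whose inner vertices lie in $\beta$ and avoid all red trees of $X\cup Y$. Blue trees are disjoint, so these paths have disjoint interiors. Contracting the red trees of $X\cup Y$ and shortening the paths to edges gives a minor of $G$ in which every $p\in X$ has a neighbor in each $Y_a$. Observation~\ref{obs:three} yields $|X|\le2|Y|$.

We obtain a set $F_3$ and at least $\delta_3tn$ distinct edges of $\Gamma$, where $\delta_3=(\delta_2/6)^6/300$. For each of these edges, the red end is the only neighbor of the blue end in $F_3$. Each blue tree is incident with at most one such edge. Hence $\delta_3tn\le n$, and $t\le1/\delta_3=O(\delta^{-216})$.
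\end{proof}

\section{Toolkit for divide and conquer}\label{sec:toolkit}

\begin{definition}
A \emph{split} is a pair $(Q,A)$, where $Q$ is a nonempty admissible set and $A\subseteq E(G)$. Let $Z$ be the set of vertices on the paths in the cell forest of $Q$ from the ends of the edges of $A$ to their roots. A site $p\notin Q$ \emph{survives} if $Q\cup\{p\}$ is admissible and $\cell_{Q\cup\{p\}}(p)$ avoids $Z$. This cell then lies in one component of $G-Z$, and the survivors with the same component form a \emph{group}. The split \emph{halves} an admissible set $D$ if $Q\subseteq D$, every site of $D\setminus Q$ survives, and no group contains more than $|D|/2$ sites of $D$.
\end{definition}

\begin{lemma}\label{lem:groups}
Let $p,q$ lie in different groups of a split $(Q,A)$. Then $p<_zq$ for all $z\in\cell_{Q\cup\{p\}}(p)$. In particular, $p$ and $q$ are compatible.
\end{lemma}
\begin{proof}
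Such a vertex $z$ is not in $\cell_{Q\cup\{q\}}(q)$, so $p<_z\own_Q(z)<_zq$. This applies to every $z\in B_p$, and symmetrically for $B_q$.
\end{proof}

\begin{lemma}\label{lem:sep}
Let $D$ be a nonempty admissible set with costs $c\colon D\to\mathbb R_{>0}$, and let $\sigma=(\sum_{p\in D}c(p)^2)^{1/2}$. There is a split $(Q,A)$ that halves $D$ and has the following properties.
\begin{enumerate}
\item[(a)] $A$ consists of portals of $Q$ and at most $14$ edges of $W$.
\item[(b)] $\Del(D)$ has a subgraph $\Lambda$ with vertex set $Q$ and at most $10$ components such that
\[
\operatorname{cost}(\Lambda):=\sum_{pq\in E(\Lambda)}\max\{c(p),c(q)\}\le122\sigma .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Write $H=H_D$ and $k=|D|$, and let $H^*$ be the dual of $H$. Assign each site to a face that has it as a corner. The \emph{weight} of a set of faces is the number of sites assigned to it. Note that $c(p)\le\sigma$ for all $p$.

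\paragraph{Heights.}
For each edge $uv$ of $\Del(D)$, choose a representing edge of $H$ and a support $X$ of it so that $\max_{s\in X}c(s)$ is smallest. Call this value $\len(uv)$. Then $\max\{c(u),c(v)\}\le\len(uv)\le\sigma$. Also, the three sides of a trichromatic face have length at most the largest cost of its corners.

Fix a site $o\in D$, and let $d(p)$ be the distance from $o$ to $p$ under $\len$. Let $\mathcal T$ be a shortest-path tree, realized in $H$ by the chosen edges. Define $h(p)=d(p)+c(p)$. If $u$ is the parent of $v$, then $h(v)>d(v)\ge h(u)$. The heights of adjacent sites differ by at most $2\sigma$.

For real $x$, let $L_x=\{p\in D:|h(p)-x|\le2c(p)\}$, and let $c(L_x)$ be its total cost. Then
\begin{equation}\label{eq:int}
\int_{\mathbb R}c(L_x)\,dx=4\sigma^2 .
\end{equation}

\paragraph{Regions.}
A site is \emph{$x$-low} if $h(p)<x$. An \emph{$x$-region} is a component of the subgraph of $H^*$ induced by the faces with no $x$-low corner. The $x$-low sites induce a subtree of $\mathcal T$, or there are none. So the faces with an $x$-low corner are connected in $H^*$. Hence the complement of an $x$-region $K$ is connected or empty. The set $\partial K$ of edges of $H$ between $K$ and its complement is therefore a cycle or empty.

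Suppose $\partial K$ is a cycle other than a loop. Each of its edges $uv$ lies on a face outside $K$ whose third corner $w$ satisfies $h(w)<x\le\min\{h(u),h(v)\}$. This face is trichromatic, so the edge has support $\{u,v,w\}$. Let $m$ be a most expensive corner. The heights of the corners differ by at most $2c(m)$, and $x$ lies between two of them. Hence $m\in L_x$. If $m=w$, then
\[
x\le h(u)\le d(w)+c(w)+c(u)<x+c(u),
\]
so $u\in L_x$, and likewise $v\in L_x$. In every case a most expensive end of $uv$ lies in $L_x$. Thus the edges of $\partial K$ have total cost at most $2c(L_x)$.

Now attach each distinct third corner $w$ to an end of one of its edges $uv$. This costs at most $\max\{c(u),c(v)\}$, unless $w$ is the most expensive corner. In that case it costs $c(w)$, and $w\in L_x$. Altogether, the supports of the edges of $\partial K$ span a connected subgraph of $\Del(D)$ of cost at most $5c(L_x)$.

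\paragraph{A balanced edge set.}
Let $x^*$ be the supremum of all $x$ for which some $x$-region has weight more than $k/2$. By \eqref{eq:int}, there are $x_1\in(x^*-\sigma,x^*)$ and $x_2\in(x^*,x^*+\sigma)$ with $c(L_{x_1}),c(L_{x_2})\le4\sigma$. Regions shrink as $x$ grows. So there is an $x_1$-region $K_0$ of weight more than $k/2$, while every $x_2$-region has weight at most $k/2$.

The edges outside $\mathcal T$ form a spanning tree of $H^*$. Choose a face $f$ whose removal from this tree leaves components of weight at most $k/2$. Let $J_0$ consist of the edges of $H$ on $f$ and of three paths of $\mathcal T$, from $o$ to the corners of $f$. It contains the fundamental cycles of the non-tree edges on $f$. Hence every component of $H^*-J_0$ is $\{f\}$ or has weight at most $k/2$.

On each of the three paths, we \emph{keep} an edge from a parent $u$ to a child $v$ if $h(v)\ge x_1$ and $h(u)<x_2+2\sigma$. Such an edge satisfies $d(u)\ge x_1-2\sigma$ and $d(v)\le x_2+3\sigma$. So the kept edges of each path form a subpath of length at most $7\sigma$.

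An edge with $h(v)<x_1$ has both its faces outside $K_0$. The edges with $h(u)\ge x_2+2\sigma$ form a final segment of their path. No face at a site of this segment has an $x_2$-low corner. So, for the $j$-th path, all these faces lie in a single $x_2$-region $K_j$. We omit $K_j$ if the segment has no edge.

Let $J$ consist of $\partial K_0,\dots,\partial K_3$, the kept edges, and the edges of $H$ on $f$. We claim that every component $\Phi$ of $H^*-J$ is $\{f\}$ or has weight at most $k/2$. The set $\Phi$ is contained in or disjoint from each $K_j$. The claim is clear if $\Phi$ lies outside $K_0$ or inside one of $K_1,K_2,K_3$. Otherwise no face of $\Phi$ is incident with an edge of $J_0\setminus J$. Then $\Phi$ lies in a component of $H^*-J_0$, and the claim follows.

\paragraph{The split.}
Call an edge of $J$ \emph{exceptional} if it is a loop or lies on $f$. There are at most seven such edges. Every other edge of $J$ has a support, fixed above. Let $Q$ consist of these supports and the ends of the exceptional edges.

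The graph $\Lambda$ is the union of the following pieces. Each of the at most four cycles $\partial K_j$ contributes a single vertex or a connected graph of cost at most $20\sigma$. Each of the three kept subpaths contributes its edges, with the third site of each support attached to an end; this costs at most $14\sigma$. The corners of $f$ are added as vertices. This proves (b).

Let $A$ consist of the non-exceptional edges of $J$ and, for each exceptional edge, the set given by Lemma~\ref{lem:W}. Then (a) follows from Lemma~\ref{lem:portal}. With respect to $D$, all ends of edges in $A$ are owned by sites of $Q$. By (V), so are all vertices of $Z$. Hence every site of $D\setminus Q$ survives.

A site $p\in D\setminus Q$ is incident with no edge of $J$. So all faces with corner $p$ lie in one component $\Phi(p)\ne\{f\}$ of $H^*-J$. Each component equals $\Phi(p)$ for at most $k/2$ sites $p$. It remains to show that $p,q\in D\setminus Q$ lie in different groups if $\Phi(p)\ne\Phi(q)$.

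Let $C\subseteq J$ be the boundary of $\Phi(p)$ in $H$. The sum $\sum_{a\in C}\pi_D(a)$ is even and agrees outside the cell forest with the boundary of $\Phi(p)$ in $G$. Since a forest contains no nonempty even set, the two are equal. So the sum separates $r_p$ from $r_q$. By Lemma~\ref{lem:W}, it still does after we replace each exceptional edge by its set from $W$. All vertices of the resulting even set lie in $Z$. Thus $r_p$ and $r_q$ lie in different components of $G-Z$.
\end{proof}

\section{The algorithm}\label{sec:algo}

For $1\le k\le n$, put $\lambda=\log(2n/k)\ge1$. We use the estimates
\begin{equation}\label{eq:sum}
\log n\le\lambda+\log k=O(\sqrt k\,\lambda)
\qquad\text{and}\qquad
\sum_{i\ge0}\sqrt{k/2^i}\,(\lambda+i+1)=O(\sqrt k\,\lambda).
\end{equation}
Consider a recursion that halves its parameter and makes $(2n/k')^{O(\sqrt{k'})}n^{O(1)}$ calls at parameter $k'$. By \eqref{eq:sum}, it makes $(2n/k)^{O(\sqrt k)}$ calls in total when started with $k$.

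\subsection{Listing splits}

Let $\gamma\ge2$ be an absolute constant, to be fixed in Lemma~\ref{lem:skel}. For $j\ge0$ with $2^j\le n$, put $\Delta_j=(2n/2^j)^\gamma$.

\begin{definition}
A \emph{skeleton of order $j$} is a set $E_j$ of at most $2^j\Delta_j$ pairs of sites such that, for every admissible $D$, the graph $\Del(D)-E_j$ has no matching with $2^j$ edges.
\end{definition}

The set of all pairs is a skeleton of order $0$, and we always take it as $E_0$.

\begin{lemma}\label{lem:list}
There is a constant $\kappa$, independent of $\gamma$, with the following property. Given $k\le n$ and skeletons $E_0,\dots,E_\ell$ with $2^\ell\le k<2^{\ell+3}$, one can enumerate $(2n/k)^{O(\sqrt k)}$ splits with $|Q|\le\kappa\sqrt k$ such that every nonempty admissible set of size at most $k$ is halved by one of them. This takes time $(2n/k)^{O(\sqrt k)}|I|^{O(1)}$ and polynomial space.
\end{lemma}
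\begin{proof}
Let $D$ be such a set. For $j\le\ell$, let $U_j$ consist of the vertices of a maximal matching of $\Del(D)-E_j$ and of the sites of degree more than $\Delta_j$ in $E_j$. Then $|U_j|\le4\cdot2^j$ and $U_0=\emptyset$. The \emph{level} $j(p)$ of $p\in D$ is the largest $j\le\ell$ with $p\notin U_0\cup\dots\cup U_j$. We set
\[
c(p)=\log\bigl(2n/2^{j(p)}\bigr),\qquad\text{so that}\qquad\lambda\le c(p)\le\lambda+3+\ell-j(p).
\]
At most $|U_{j+1}|\le2^{j+3}$ sites have level $j<\ell$. Therefore
\[
\sigma^2=\sum_{p\in D}c(p)^2\le k(\lambda+3)^2+\sum_{i\ge1}2^{\ell-i+3}(\lambda+3+i)^2=O(k\lambda^2).
\]
Let $(Q,A)$ and $\Lambda$ be given by Lemma~\ref{lem:sep}. Each edge of $\Lambda$ costs at least $\lambda$. So $|Q|\le10+122\sigma/\lambda\le\kappa\sqrt k$ for a constant $\kappa$ that does not depend on $\gamma$.

We now encode $Q$ with few bits. Let $pq$ be an edge of $\Lambda$, and let $j=\min\{j(p),j(q)\}$. Neither end lies in $U_j$. Hence $pq\in E_j$, and both ends have degree at most $\Delta_j$ in $E_j$. Given one end, we describe the other by $\ell-j$ in unary, followed by its position among the neighbors in $E_j$. Both parts take $O(\log(2n/2^j))=O(\max\{c(p),c(q)\})$ bits.

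Take a spanning forest of $\Lambda$. Write down one site of each of its at most ten trees, and then a depth-first traversal of each tree with the edges encoded as above. This uses $O(\log n+\sigma)=O(\sqrt k\,\lambda)$ bits. Decoding needs only the skeletons and not $D$.

The algorithm tries all bit strings of this length. It keeps those that decode to a nonempty admissible set $Q$ with $|Q|\le\kappa\sqrt k$. For each such $Q$, it tries all sets $A$ that consist of portals of $Q$ and at most $14$ edges of $W$. There are $2^{9|Q|}n^{O(1)}$ of them, and the bound follows from \eqref{eq:sum}.
\end{proof}

\subsection{Computing skeletons}

\begin{lemma}\label{lem:find}
There is a constant $\alpha\in(0,1]$, independent of $\gamma$, with the following property. Let $j\ge1$ and $k=2^{j+1}\le n$. Given skeletons $E_0,\dots,E_{j-1}$ and a set $\mathcal L$ of links, one can compute a clean matching in $\mathcal L$ in time $(2n/k)^{O(\sqrt k)}|I|^{O(1)}$ and polynomial space. It has at least $\alpha2^j$ links if $\mathcal L$ contains a clean matching with $2^j$ links.
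\end{lemma}
\begin{proof}
Put $\varepsilon_i=\kappa2^{(3-i)/2}$, and choose a constant $i_0\ge1$ with $\sum_{i>i_0}\varepsilon_i\le1/2$. We define a procedure $\mathsf{Find}(\mathcal L,i)$ for $i\le j$. If $i\le i_0$, it returns one link of $\mathcal L$, or the empty set if there is none. Otherwise it returns the largest of the following candidates.
\begin{itemize}
\item The set $\mathsf{Find}(\mathcal L,i-1)$.
\item For each split $(Q,A)$ listed by Lemma~\ref{lem:list} with parameters $2^{i+1}$ and $\ell=i-1$, the union of $\mathsf{Find}(\mathcal L_X,i-1)$ over all groups $X$. Here $\mathcal L_X$ consists of the links of $\mathcal L$ with both sites in $X$ and no blocker in $Q$.
\end{itemize}
A link $(p,q,x,y)\in\mathcal L_X$ has $x\in\cell_{Q\cup\{p\}}(p)$ and $y\in\cell_{Q\cup\{q\}}(q)$. By Lemma~\ref{lem:groups}, the sites of other groups do not block it and are compatible with $p$ and $q$. So every candidate is a clean matching.

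Let $\alpha_i=2^{-i_0}$ for $i\le i_0$, and $\alpha_i=(1-\varepsilon_i)\alpha_{i-1}$ for $i>i_0$. We show by induction on $i$ that $\mathsf{Find}(\mathcal L,i)$ returns at least $\alpha_im$ links whenever $\mathcal L$ contains a clean matching $M$ with $m\le2^i$ links. This is clear for $i\le i_0$. If $m\le2^{i-1}$, the first candidate suffices.

Otherwise consider a listed split that halves $V(M)$. At most $\kappa2^{(i+1)/2}\le\varepsilon_im$ links of $M$ have a site in $Q$. Every other link $(p,q,x,y)$ of $M$ has two surviving sites and no blocker in $Q$. The cells of $p$ and $q$ contain the adjacent vertices $x$ and $y$, so the two sites lie in the same group $X$. Hence the link belongs to $\mathcal L_X$. Each group receives at most $m/2\le2^{i-1}$ of these links. By induction, the candidate has at least $\alpha_{i-1}(1-\varepsilon_i)m$ links.

We can take $\alpha=2^{-i_0-1}$, since $\alpha_i\ge\alpha$ for all $i$. The run time follows from \eqref{eq:sum}.
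\end{proof}

\begin{lemma}\label{lem:skel}
For a suitable constant $\gamma$, skeletons of all orders $j$ with $2^{j+1}\le k$ can be computed in time $(2n/k)^{O(\sqrt k)}|I|^{O(1)}$ and polynomial space, for any given $k\le n$.
\end{lemma}
\begin{proof}
Suppose $E_0,\dots,E_{j-1}$ are known. Start with $E_j=\emptyset$, and apply Lemma~\ref{lem:find} to the set of all links whose pair of sites is not in $E_j$. If the result has at least $\alpha2^j$ links, add the pairs of $\lceil\alpha2^j\rceil$ of them to $E_j$ and repeat. Otherwise stop. At that point no graph $\Del(D)-E_j$ has a matching with $2^j$ edges.

The added matchings satisfy the hypothesis of Theorem~\ref{thm:rs} with $\delta=\alpha2^j/n$. So there are at most $C(2n/2^j)^{216}$ of them, where $C\ge1$ does not depend on $\gamma$. Each has at most $2^j$ pairs, and $2n/2^j\ge2$. Hence $|E_j|\le2^j\Delta_j$ for $\gamma=216+\lceil\log C\rceil$. Each order needs at most $n^2$ rounds, and the run time follows from Lemma~\ref{lem:find} and \eqref{eq:sum}.
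\end{proof}

\subsection{Optimization}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first compute the skeletons of Lemma~\ref{lem:skel}. A recursive call receives a set $S'\subseteq S$, profits $g$, and a bound $k'\le k$. For each $i\le k'$ it returns a best admissible subset of $S'$ of size $i$. The case $k'=1$ is trivial.

For $k'\ge2$, apply Lemma~\ref{lem:list} with parameters $k'$ and $\ell=\lfloor\log k'\rfloor-1$. Its list refers to the original system, and we use only the splits $(Q,A)$ with $Q\subseteq S'$. For such a split, define new profits for the surviving sites by
\[
g'_z(p)=g_z\bigl(\own_{Q\cup\{p\}}(z)\bigr)-g_z\bigl(\own_Q(z)\bigr).
\]
Let $\val'$ be the corresponding value. If $X_1,\dots,X_m$ are admissible subsets of distinct groups, then $Q\cup X_1\cup\dots\cup X_m$ is admissible by Lemma~\ref{lem:groups}. At each vertex $z$, at most one group has a site that precedes $\own_Q(z)$. Therefore
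\[
\val(Q\cup X_1\cup\dots\cup X_m)=\val(Q)+\sum_{i=1}^m\val'(X_i).
\]

For each group, we recurse on its intersection with $S'$, with profits $g'$ and bound $\lfloor k'/2\rfloor$. A knapsack dynamic program over the groups finds the best union of each size. For each size, we return the best set over all splits.

Every returned set is admissible. Conversely, a nonempty optimal set of size at most $k'$ is halved by some listed split. For that split, induction and the displayed identity show that we find a set of the same size and at least the same value. By \eqref{eq:sum}, there are $(2n/k)^{O(\sqrt k)}$ calls. The recursion has depth $O(\log k)$ and the splits are generated one at a time, so the space is polynomial. Finally, $\sqrt k\log(2n/k)=O(\sqrt n)$ for all $k\le n$.
\end{proof}

\section{Expressing problems as Voronoi systems}

\begin{lemma}\label{lem:metric}
Let $G$ be a connected planar graph with positive edge lengths. Let each site $p$ have a nonempty connected vertex set $B_p$ and a number $\rho_p$. Order the sites at $z$ by $d_p(z)=\dist(B_p,z)-\rho_p$, breaking ties by a fixed order of the sites. In polynomial time one can choose roots and trees that make this a Voronoi system.
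\end{lemma}
\begin{proof}
Choose $r_p\in B_p$. Let $T_p$ be a spanning tree of $G[B_p]$, extended by a forest of shortest paths from $B_p$. Let $p,q$ be compatible with $p<_zq$, and let $z'$ be the parent of $z$ in $T_p$. If $z'\in B_p$, then $p<_{z'}q$ by compatibility. Otherwise, writing $\ell$ for the length of $zz'$, we have $d_p(z')=d_p(z)-\ell$ and $d_q(z')\ge d_q(z)-\ell$. Again $p<_{z'}q$, and (V) follows by induction along the path.
\end{proof}

\subsection{Packing}

\begin{proof}[Proof of Corollary~\ref{cor:pack}]
For connected vertex sets of a planar graph, make the graph connected and give all edges unit length. Apply Lemma~\ref{lem:metric} with $\rho_p=0$. Two sites are then compatible exactly if their bodies are disjoint. Let $g_z(p)$ be the weight of $p$ if $z=r_p$, and $0$ otherwise. Every site of an admissible set owns its root, so the value of the set is its weight. Now apply Theorem~\ref{thm:main}.

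For geometric objects, subdivide all their edges at the intersection points. Extend the result to a straight-line triangulation of a bounding box. Each object is a union of vertices, edges and triangles. So its vertices form a connected set, and two objects meet exactly if they share a vertex. The triangulation has polynomial size, and the first case applies.
\end{proof}

\subsection{Covering and facility location}

\begin{proof}[Proof of Corollary~\ref{cor:fl}]
In a planar graph, apply Lemma~\ref{lem:metric} with $B_p=\{r_p\}$, the location of $p$. Let $-g_z(p)$ be the sum of the penalties that the clients at $z$ pay when served by $p$, plus $w_p$ if $z=r_p$. For admissible $D$, the expression \eqref{eq:fl} equals $-\val(D)$.

If two sites are incompatible, we can name them $p,q$ so that $q<_{r_p}p$. By the triangle inequality, $q<_zp$ then holds for all $z$. Removing $p$ from a set that contains $q$ changes no minimum in \eqref{eq:fl} and does not increase the opening cost. So some optimal set is admissible, and Theorem~\ref{thm:main} applies.

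In the plane, we follow the reduction of~\cite{MP}. Draw the segments between all facilities and all clients, and let $G$ be the resulting plane graph, with $N$ vertices. Round its edge lengths up to multiples of $\varepsilon$. The distance in $G$ between a facility and a client then exceeds the Euclidean distance by an amount between $0$ and $N\varepsilon$.

For a fixed client $z$, the difference of two exact values $\dist(p,z)-\rho_p$ is an algebraic number of degree at most four and polynomial bit size. So it is zero or has absolute value at least $2^{-|I|^{O(1)}}$. We choose $\varepsilon$ so that $N\varepsilon$ is below this bound. The owner of each client then minimizes the exact value. We define the profits from the exact penalties and argue as before.
\end{proof}

The covering problems of Table~\ref{tab} use threshold penalties: $f_z(x)=0$ for $x\le\tau_z$, and otherwise $f_z(x)$ exceeds the sum of all opening costs.
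\begin{itemize}
\item For domination in disk graphs, each disk is both a facility and a client, and $\rho_p$ and $\tau_z$ are the radii.
\item For covering points by disks, $\rho_p$ is the radius and $\tau_z=0$.
\item For hitting disks by points, $\rho_p=0$ and $\tau_z$ is the radius.
\item For distance-$d$ domination, $\rho_p=0$ and $\tau_z=d$.
\end{itemize}
Facility location and \textsc{$k$-Median} use $\rho_p=0$ and $f_z(x)=x$.

\appendix
\section{Proof of Lemma~\ref{lem:W}}\label{app}

\paragraph{Construction.}
Fix an outer face and, for each site $p$, a face $f_p$ incident with $r_p$. A \emph{frame} consists of an admissible set $U$ of one or two sites and a spanning tree $T$ of $G$, as follows. If $|U|=1$, then $T$ is the cell forest of $U$. If $|U|=2$, then $T$ is the cell forest together with an edge $e$ that joins the two cells. We require $e$ to be a portal of some admissible set of at most three sites that contains $U$. By Lemma~\ref{lem:portal}, there are $O(n^3)$ frames.

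Fix a frame. The edges outside $T$ form a spanning tree of the dual, which we root at the outer face. For $b\notin T$, the faces inside the fundamental cycle $C(b)$ are those below $b$ in this dual tree. For a site $p\notin U$ such that $U\cup\{p\}$ is admissible, let $C_p=\cell_{U\cup\{p\}}(p)$. We say that $p$ \emph{touches} an edge if an end of the edge lies in $C_p$.

For any three such sites $p_1,p_2,p_3$, not necessarily distinct, consider the path in the dual tree from the lowest common ancestor of $f_{p_1}$ and $f_{p_2}$ to the root. Put into $W$ the first edge of this path that $p_3$ does not touch, if there is one. Put also the edge $e$ of each frame into $W$. Then $|W|=O(n^6)$, and $W$ can be computed in polynomial time.

\paragraph{Correctness.}
Let $D,a,u,v$ be as in the lemma, and put $U=\{u,v\}$. If $u\ne v$, let $e$ be an edge of $H_D$ between $u$ and $v$ that has a support. By Lemma~\ref{lem:portal}, we obtain a frame. No site of $D\setminus U$ touches $a$ or $e$.

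Let $b\notin T$ be touched by no site of $D\setminus U$. Then its ends are owned by sites of $U$ with respect to $D$. So $C(b)$ equals $\pi_D(b)$ or $\pi_D(b)+\pi_D(e)$. If $a=e$, or if no root of $D\setminus U$ lies inside $C(a)$, we can therefore take $A=\emptyset$ or $A=\{e\}$.

Otherwise it suffices to find $b\in W\setminus T$, touched by no site of $D\setminus U$, such that $C(a)$ and $C(b)$ enclose the same roots of $D\setminus U$. Indeed, $C(a)+C(b)$ is then the required even set, for $A=\{b\}$ or $A=\{b,e\}$.

We use the following fact. Suppose $p\in D\setminus U$ does not touch an edge $b\notin T$. By (V), the paths in the cell forest of $U$ from the ends of $b$ and $e$ to the roots avoid $C_p$. So $C(b)$ avoids the connected set $C_p$. Consequently, both faces of every edge touched by $p$ lie on the same side of $C(b)$ as $f_p$.

Let $P\ne\emptyset$ be the set of sites of $D\setminus U$ whose roots lie inside $C(a)$. The lowest common ancestor of the faces $f_p$ with $p\in P$ is that of two of them, say $f_{p_1}$ and $f_{p_2}$. The path from this ancestor to the root of the dual tree contains $a$. By the fact, the edges of this path touched by a site $p\in P$ form an initial segment, which ends before $a$. Choose $p_3\in P$ for which this segment is longest, and let $b$ be the first edge after it.

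Then $b\in W$, no site of $P$ touches $b$, and $C(b)$ encloses the roots of all sites in $P$. Moreover, every face inside $C(b)$ lies inside $C(a)$. Applying the fact to $a$ shows that the sites of $D\setminus(U\cup P)$ do not touch $b$ and have their roots outside $C(b)$. Thus $b$ has the required properties. \qed

\end{document}
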